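# On the Gorenstein locus of the Hilbert scheme of at most 69 points in $\mathbb P^4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, over an algebraically closed field of characteristic zero, the Gorenstein locus of the Hilbert scheme of $d$ points in $\mathbb P^4$ is irreducible for $d\le 69$. For $d=70,71$ it has at most two components. The proof rests on restrictions, valid in every embedding dimension, on the integral closure of the ideal of a Gorenstein fat point that cannot be deformed to a reducible scheme.

## 1. Introduction and notation

Throughout, $k$ is an algebraically closed field of characteristic zero. Gorenstein schemes form an open subset $\mathcal Hilb^G_d(\mathbb P^N)$ of the Hilbert scheme of $d$ points in $\mathbb P^N$. It is irreducible exactly when all the schemes it parametrizes are smoothable, which is always the case for $N\le3$.

Casnati and Notari [C–N] proved irreducibility for $d\le9$ and every $N$. Casnati, Jelisiejew and Notari [C–J–N] extended this to $d\le 13$, and to $d=14$ when $N\le5$. Both papers also allow characteristic at least $5$. For $N\ge6$ the bound $13$ is optimal, by an example going back to [I–E].

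The first ambient space in which the question is non-trivial is $\mathbb P^4$. There the locus is reducible for $d\ge140$ (see [B–B], Section 6, which uses [Ia]). The problem list [Je] asks for the least $d$ for which it is reducible, and records the bounds $15\le d\le140$. In Section 5 we prove the following two theorems.

**Theorem A.** *The locus $\mathcal Hilb^G_d(\mathbb P^4)$ is irreducible for $d\le69$.*

**Theorem B.** *For $d=70,71$ the locus $\mathcal Hilb^G_d(\mathbb P^4)$ has at most two components. If there is a second one, its general point is the union of $d-70$ reduced points and of a fat point with Hilbert function $(1,4,10,20,20,10,4,1)$.*

It suffices to deform each local Gorenstein algebra of degree $d\ge2$ to a non-local one. We call the algebra *cleavable* if this is possible and *uncleavable* otherwise. These are the limit-reducible and the strongly non-smoothable algebras of [C–J–N]. Instead of the algebras, we classify the integral closures of their ideals, by means of the next theorem.

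**Theorem C.** *Let $A=k[[x_1,\dots,x_N]]/I$, $N\geq2$, be an uncleavable Gorenstein algebra of degree $d\ge2$, and let $J$ be the integral closure of $I$.*

1. *We have $I:J\subseteq J$. In particular the colength of $J$ is at most $d/2$.*
2. *Each Rees valuation $v$ of $J$ has log discrepancy $a(v)\le (N-3)v(J)+1$.*
3. *If equality holds in (2) for all Rees valuations, then $\overline{J^2}\subseteq I$.*

Theorem C is proved in Section 2. In Section 3 we list the ideals of colength at most $35$ in four variables that satisfy (2). In Section 4 we deform the corresponding algebras. No computer calculation is used.

Several ingredients have antecedents. Lemma 2.5 is a version, along possibly singular arcs, of the ray families of [C–J–N]. The deformation behind Lemma 2.4 is a double link, and the resulting inequality is akin to the numerical obstruction to being licci in [H–U]; see also [Ni] for singularities of pairs under linkage. Lemma 3.1 uses monomial degeneration in the manner of [dF–E–M]. Lemma 4.2 presents Gorenstein algebras as anticanonical divisors on curves, as in [Bo] and [Kl].

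### Notation

We set $S=k[[x_1,\dots,x_N]]$, with maximal ideal $\mathfrak m$ and order valuation $\operatorname{ord}$, and $\ell(\mathfrak a)=\dim_kS/\mathfrak a$. The part of degree $j$ of $f\in S$ is $f_j$. An *arc* $\gamma$ is a non-constant local homomorphism $\gamma^*\colon S\to k[[t]]$. The order along it is $\operatorname{ord}_\gamma$, and $[t^j]$ denotes the coefficient of $t^j$.

Valuations are divisorial, with value group $\mathbb Z$. We write $\{v\ge\nu\}$ for the ideal of all $f$ with $v(f)\ge\nu$. The log discrepancy of $v$ on a smooth model $Y$ is $a_Y(v)$. If $u_1,\dots,u_c$ are regular parameters at the generic point of the centre of $v$, then
$$a_Y(v)\ge v(u_1)+\dots+v(u_c),\tag{1.1}$$
and $a_Y(v)=c$ only if $v$ is the order of vanishing along its centre. Recall that $\overline{J^j}=\bigcap\{v\ge j\,v(J)\}$, where $v$ runs over the Rees valuations of $J$ ([H–S], Chapter 10).

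## 2. The locus $\mathcal Hilb^G_d(\mathbb P^N)$

A *functional* is a linear form $\lambda$ on $S$ vanishing on a power of $\mathfrak m$. Let $I_\lambda$ be the radical of the bilinear form $(f,f')\mapsto\lambda(ff')$, and let $\operatorname{rk}\lambda$ be its rank. The algebras $A_\lambda=S/I_\lambda$ are exactly the Artinian Gorenstein quotients of $S$, and $\dim_k A_\lambda=\operatorname{rk}\lambda$. We call $\lambda$ cleavable if $A_\lambda$ is. This does not depend on the embedding, since generators of an algebra lift to its deformations.

For an ideal $\mathfrak a\supseteq I_\lambda$ the orthogonal is $\mathfrak a^\perp=I_\lambda:\mathfrak a$. We call $\mathfrak a$ *coisotropic* if $\mathfrak a^\perp\subseteq\mathfrak a$. Denote by $\lambda|\mathfrak a$ the restriction of the bilinear form to $\mathfrak a\times\mathfrak a$. For every ideal of finite colength,
$$\operatorname{rk}\lambda\le2\ell(\mathfrak a)+\operatorname{rk}(\lambda|\mathfrak a),\quad\text{with equality if $\mathfrak a$ is coisotropic.}\tag{2.1}$$

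*Remark 2.2.* In an irreducible family of functionals of rank at most $d$, those of rank $d$ form an open subset, which maps to the Hilbert scheme. Cleavability is a closed condition. Thus, if one member is uncleavable of rank $d$, so is the general member.

If $O$ is the complete local ring of a reduced curve, $\widetilde O=\prod k[[t]]$ denotes its normalization.

**Lemma 2.3.** *Let $A=O/\mathfrak i$ have finite degree at least $2$. If some $w\in\operatorname{Frac}(O)\setminus\widetilde O$ satisfies $w\mathfrak i\subseteq O$, then $A$ is cleavable.*

*Proof.* Multiplication by $1+\epsilon w$ maps $\mathfrak i[[\epsilon]]$ to $O[[\epsilon]]$ and is injective modulo $\epsilon$. Its cokernel is therefore a finite flat $k[[\epsilon]]$-algebra with special fibre $A$.

On some branch $w=t^{-e}$ with $e>0$, for a suitable parameter $t$. Put $\epsilon=-s^e$. At the point $t=s$ of that branch the curve is smooth and $\mathfrak i$ is the unit ideal. The generic fibre is defined there by $1-s^e/t^e$, which has a simple zero. So the generic fibre has a reduced point, and it is not local. ∎

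**Lemma 2.4.** *Let $O=S/\mathfrak p$ be a reduced Gorenstein curve. An uncleavable functional $\lambda$ vanishing on $\mathfrak p$ vanishes on the conductor of $O$.*

*Proof.* The dualizing module of $O$ consists of the meromorphic forms $\alpha$ with $\operatorname{Res}(O\alpha)=0$, where $\operatorname{Res}$ is the sum of the residues on the branches. Let $\omega$ generate it. The conductor is $\prod t^{c_i}k[[t]]$, where the $c_i$ are the pole orders of $\omega$ ([Se], Chapter IV).

Write $\lambda(f)=\operatorname{Res}(fw\omega)$ with $w\in\operatorname{Frac}(O)$. For $f\in I_\lambda$ we get $fw\omega\in O\omega$, that is, $fw\in O$. Hence $w\in\widetilde O$ by Lemma 2.3, and the statement follows. ∎

**Lemma 2.5.** *Let $\gamma$ be an arc, $u\in k[[t]]$ a unit and $m\ge0$. For polynomials $f$ set*
$$\theta_\epsilon(f)=\sum_{j\ge m}\epsilon^{j-m}[t^j](u\,\gamma^*f).$$
*A functional $\lambda$ of rank $d\ge2$ is cleavable if, for some ideal $\mathfrak a$,*
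$$2\ell(\mathfrak a)+\operatorname{rk}((\lambda-\theta_0)|\mathfrak a)+\operatorname{rk}(\theta_\epsilon|\mathfrak a)\le d.$$

*Proof.* As in (2.1), the form $\lambda_\epsilon=\lambda-\theta_0+\theta_\epsilon$ on $k[[\epsilon]][x_1,\dots,x_N]$ has rank at most $d$. Choose $d$ polynomials giving a basis of $A_\lambda$. Their Gram matrix is invertible, so their orthogonal complement is the radical of $\lambda_\epsilon$. The quotient by the radical is thus a flat deformation of $A_\lambda$.

Over $k((\epsilon))$, the form $\lambda_\epsilon$ is the sum of a functional supported at the origin and of a non-zero multiple of the evaluation at $\gamma(\epsilon)\ne0$. Hence the generic fibre has a reduced point. ∎

*Proof of Theorem C.* Write $I=I_\lambda$.

**(1)** By the valuative criterion there are finitely many arcs $\gamma_i$ and integers $\nu_i$ with $J=\bigcap\{\operatorname{ord}_{\gamma_i}\ge\nu_i\}$. Raise the bounds from $0$ to $\nu_i$, one unit at a time. If $J$ is not coisotropic, we find a coisotropic ideal $\mathfrak b=\bigcap\{\operatorname{ord}_{\gamma_i}\ge e_i\}$ whose successor $\mathfrak b'\supseteq I$ is not coisotropic.

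Here $\mathfrak b'$ is the kernel on $\mathfrak b$ of $\xi=[t^b]\gamma^*$, where, say, $\gamma=\gamma_1$ and $b=e_1$. Write $\mathfrak b'^\perp=\mathfrak b^\perp+kg$, with $\lambda(gf)=\xi(f)$ for $f\in\mathfrak b$. Below, products of linear forms denote symmetric bilinear forms.

Suppose that $g\in\mathfrak b$. Then $\mathfrak b'^\perp\subseteq\mathfrak b$, so $\mathfrak b^\perp\subseteq\mathfrak b'$. Therefore $g\notin\mathfrak b'$, that is, $\lambda(g^2)=\xi(g)\neq0$. Subtracting $\xi^2/\xi(g)$ lowers the rank of $\lambda|\mathfrak b$ by one. Lemma 2.5 applies with $\mathfrak a=\mathfrak b$, $m=2b$ and $u=1/\xi(g)$, a contradiction.

Thus $g\notin\mathfrak b$. The ideal $\mathfrak a=\mathfrak b+kg$ is coisotropic, and there is $h\in\mathfrak b^\perp$ with $\lambda(gh)=1$. We have $\lambda(h^2)=0$, and after adding a multiple of $h$ to $g$ also $\lambda(g^2)=0$. On $\mathfrak a$ put $\xi=\lambda(g\,\cdot)$ and $\eta=\lambda(h\,\cdot)$. Then $\ker\eta=\mathfrak b$, and
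$$\lambda|\mathfrak a=2\xi\eta+\beta,\qquad 2\ell(\mathfrak a)+\operatorname{rk}\beta=d-2 .$$

Assume first that $\gamma^*g=t^aw$ with $w$ a unit and $a<b$. For $f\in\mathfrak a$ we can write $\gamma^*f/w=\eta(f)t^a+t^b\rho_t(f)$, with $\rho_0=\xi/w(0)$. Taking $m=a+b$ and $u=w(0)/w^2$ gives
$$\theta_\epsilon|\mathfrak a=w(0)(2\eta\rho_\epsilon+\epsilon^{b-a}\rho_\epsilon^2).$$
This form has rank at most $2$ and equals $2\xi\eta$ for $\epsilon=0$. Again Lemma 2.5 gives a contradiction.

Assume finally that $\operatorname{ord}_\gamma g\ge b$. On $\mathfrak a$ the form $\xi'=[t^b]\gamma^*$ differs from $\xi$ by a multiple of $\eta$. For some $i$ we have $a=\operatorname{ord}_{\gamma_i}g<e_i$. If $\mu=[t^{2a}]\gamma_i^*$, then $\mu|\mathfrak a$ is a non-zero multiple of $\eta^2$. By (2.1) and Remark 2.2, the functional $\lambda+s\mu$ is uncleavable of rank $d$ for general $s$. For some $c\ne0$ its restriction to $\mathfrak a$ is
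$$2\xi'\eta+c\eta^2+\beta=c(\eta+\xi'/c)^2-\xi'^2/c+\beta .$$
Lemma 2.5 with $m=2b$ and $u=-1/c$ gives the last contradiction. So $J$ is coisotropic, and $d\ge2\ell(J)$ by (2.1).

**(2)** Let $\mathfrak p$ be generated by $N-1$ general linear combinations $f^{(1)},\dots,f^{(N-1)}$ of generators of $I$. Apply Bertini's theorem on a log resolution of $I$. It shows that $O=S/\mathfrak p$ is a reduced curve whose strict transform is smooth and transverse to the exceptional divisor. This transform meets exactly the components that define Rees valuations.

Let $\gamma$ be a branch through the divisor of $v$, so that $\operatorname{ord}_\gamma J=v(J)=:\nu$. By adjunction, the dualizing module of $O$ is generated by the residue of $dx_1\wedge\dots\wedge dx_N/\prod f^{(j)}$. Its pole on $\gamma$ has order
$$c=(N-1)\nu-a(v)+1.$$

The functional $\mu=[t^{2\nu-1}]\gamma^*$ vanishes on $\mathfrak p+J^2$. By (1), (2.1) and Remark 2.2, the functional $\lambda+s\mu$ is uncleavable for general $s$. Lemma 2.4 then shows that $\mu$ vanishes on the conductor. Hence $c\ge2\nu$, which is the asserted inequality.

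**(3)** Now $c=2\nu$ on every branch, so $\overline{J^2}$ maps into the conductor. We conclude by Lemma 2.4. ∎

## 3. Integrally closed ideals of colength at most 35

From now on $N=4$.

**Lemma 3.1.** *Let $\mathfrak b\subseteq S$ be an ideal and $v$ a valuation centred at the closed point, with $a(v)\le v(\mathfrak b)+1$.*

1. *We have $\mathfrak b\subseteq\mathfrak m^2$ and $\dim(\mathfrak b+\mathfrak m^3)/\mathfrak m^3\le1$.*
2. *If $\mathfrak b\not\subseteq\mathfrak m^3$, then $\ell(\mathfrak b+\mathfrak m^4)\ge23$.*
3. *If $\mathfrak b\not\subseteq\mathfrak m^3$ and $\ell(\mathfrak b)\le35$, then $v(\mathfrak b)=4$ and $a(v)=5$.*

*Proof.* Put $\nu=v(\mathfrak b)$. After adding a high power of $\mathfrak m$ we may assume that $\mathfrak b$ is $\mathfrak m$-primary. Let $\mathfrak b_0$ be its initial ideal for a local degree order. It is a flat limit of $\mathfrak b$ with the same Hilbert function.

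The arcs meeting the divisor of $v$ transversally form a cylinder of codimension $a(v)$ ([E–L–M], Theorem 2.1). So the $(\nu-1)$-jets of $\operatorname{Spec}S/\mathfrak b$ have codimension at most $a(v)$ in $\mathbb A^{4\nu}$. Rescaling $t$ shows that each component of this jet scheme contains the zero jet. By semicontinuity the same bound holds for $\mathfrak b_0$, whose jets form a union of linear spaces $\{\operatorname{ord}_tx_i\ge w_i\}$.

After renumbering we obtain integer weights $w_1\ge\dots\ge w_4\ge1$ with $\sum w_i\le a(v)\le\nu+1$, such that no monomial of weight less than $\nu$ lies in $\mathfrak b_0$. We call such monomials *light*.

As $w_1+w_2+w_3\le\nu$, all monomials of degree at most $2$ other than $x_1^2$ are light. This gives (1).

If $\mathfrak b\not\subseteq\mathfrak m^3$, then $w_1\ge\nu/2$, so $w_2+w_3\le\nu/2$. The $19$ monomials of degree at most $3$ in $x_2,x_3,x_4$ other than $x_2^3$ are light, and so are $x_1,x_1x_2,x_1x_3,x_1x_4$. This gives (2).

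For (3), suppose that $w_2>w_3$ or $w_3>w_4$.

- There are $31$ monomials of degree at most $4$ in $x_2,x_3,x_4$ not divisible by $x_2^3$. They have weight at most $2w_2+2w_3$, with equality for at most three of them.
- There are $9$ monomials $x_1m$, with $m\ne x_2^2$ of degree at most $2$ in $x_2,x_3,x_4$. They have weight at most $w_1+w_2+w_3$, with equality for at most two of them.
- One of $x_2^3$ and $x_4^5$ is light, because $3w_2\ge\nu$ forces $w_3\le\nu/6$.

This makes at least $28+7+1=36$ light monomials, a contradiction. So $w_2=w_3=w_4=w$ with $4w\le\nu$. If $4w<\nu$ we again have $36$ light monomials. Thus $\nu=4w$ and $5w\le a(v)\le4w+1$, whence $w=1$. ∎

Let $v_H,v_L,v_P$ be the monomial valuations with weights $(2,1,1,1)$, $(2,2,1,1)$ and $(2,2,2,1)$. For a non-zero form $g$ of degree $e\le3$ set $J_g=g\,\mathfrak m^{3-e}+\mathfrak m^4$. In particular $J_g=\mathfrak m^3$ for $g=1$.

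**Proposition 3.2.** *Let $J\ne\mathfrak m^4$ be an integrally closed $\mathfrak m$-primary ideal with $\ell(J)\le35$, whose Rees valuations satisfy $a(v)\le v(J)+1$. Up to a linear change of coordinates, $J$ appears in the following table.*

| case | $J$ | $\ell(J)$ | $J^{[2]}$ |
|---|---|---|---|
| (a) | $\{v_H\ge4\}$ | $24$ | $\{v_H\ge8\}$ |
| (b) | $J_g$, with $\deg g=0,1,2,3$ | $15,25,31,34$ | $J_g^2$ |
| (c) | $J_g\cap\{v_L\ge5\}$, with $g=1,x_1$ | $30,33$ | $J_g^2\cap\{v_L\ge10\}$ |
| (d) | $J_g\cap\{v_P\ge6\}$, with $g=1,x_1$ | $30,34$ | $J_g^2\cap\{v_P\ge12\}$ |

*Moreover all the Rees valuations satisfy $a(v)=v(J)+1$, and the ideal defined in the last column satisfies $J^2\subseteq J^{[2]}\subseteq\overline{J^2}$.*

The proof occupies the rest of the section. By Lemma 3.1 and $\ell(\mathfrak m^4)=35$, the order of $J$ is $2$ or $3$. Let $Y$ be the blow-up of the closed point. Its exceptional divisor $E\cong\mathbb P^3$ has local equation $y$, and $a(v)=a_Y(v)+3v(\mathfrak m)$.

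### 3.3. The case of order 2

Each Rees valuation has $v(J)=4$ and $a(v)=5$. By (1.1), $v(\mathfrak m)=1$ and $a_Y(v)=2$, so $v$ is the order along a surface $\Xi\subset E$. If $f\in J$ has order $2$, then $f_2$ vanishes doubly along $\Xi$. Thus we may assume $f_2=x_1^2$, and then $v_H$ is the only Rees valuation. This is case (a).

### 3.4. The case of order 3

Put $\mathcal J=J\mathcal O_Y(3E)$. Each Rees valuation satisfies
$$a_Y(v)\le v(\mathcal J)+1.\tag{3.4.1}$$
By (1.1), $\mathcal J$ vanishes along the centre of $v$ if this has codimension at least $2$. It vanishes doubly if the codimension is at least $3$. Suppose we blow up a smooth centre of codimension $c$ along which $\mathcal J$ has order at least $c-1$, and remove $c-1$ times the new exceptional divisor from $\mathcal J$. Then (3.4.1), and hence these two consequences, still hold.

Let $W_j$ be the space of initial forms of degree $j$ of $J$, and let $h_j$ be its codimension. Then $W_3\ne0$ and
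$$h_3+h_4+h_5\le20.\tag{3.4.2}$$
If $\mathcal J$ has order at least $n$ along $\Xi\subset E$, then $W_j$ has order at least $n+3-j$ along $\Xi$. We now examine the Rees valuations $v\neq\operatorname{ord}$ according to their centre in $E$.

*A point $p$.* Division by $y^3$ maps $\mathfrak m^3$ onto $\mathcal O_{Y,p}/\mathfrak m_p^4$. So $\mathcal J+\mathfrak m_p^4$ has colength at most $20$, and Lemma 3.1(2) gives $\mathcal J\subseteq\mathfrak m_p^3$. For $p=[0,0,0,1]$ this says $J\subseteq\{v_P\ge6\}$, an ideal of colength $30$. Hence the cubics that $J$ induces on the exceptional $\mathbb P^3$ over $p$ have codimension at most $5$.

Suppose $v\ne v_P$. Then these cubics vanish on a surface, or are singular along a curve, or (by Lemma 3.1(1)) have proportional $2$-jets at a point. This imposes at least $10$, $8$ or $9$ conditions respectively. So $v=v_P$, and $v(J)=6$.

*A curve.* Here $W_3$ is singular along the curve and $W_4$ vanishes on it. If the union of all such centres were not a single line, we would have $h_3\ge12$ and $h_4\ge9$, against (3.4.2). So the centre is a line, say $x_1=x_2=0$, and $J\subseteq\{v_L\ge5\}$, an ideal of colength $30$.

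The parts of weight $5$ of the elements of $J$ therefore have codimension at most $5$ among the polynomials
$$p_5+x_1p_3+x_2p_3'+x_1^2p_1+x_1x_2p_1'+x_2^2p_1'',$$
whose coefficients are forms in $x_3,x_4$ of the indicated degrees. They cut conics on the fibres of the exceptional $\mathbb P^2$-bundle over the line.

Suppose $v\ne v_L$. Then the conics on a general fibre contain a fixed curve or have a fixed singular point, which imposes at least $3$ conditions. The restrictions to two distinct fibres are independent, so we get at least $6$ conditions in all. Hence $v=v_L$, and $v(J)=5$.

*At most one point or line occurs.* Indeed, each of the following alternatives contradicts (3.4.2).

- Two points give $h_3\ge16$, $h_4\ge4$, $h_5\ge1$.
- A line and a point on it give $h_3\ge13$, $h_4\ge7$, $h_5\ge1$.
- A line and a point off it give $h_3\ge17$, $h_4\ge5$.

*A surface $\Xi$.* It is a component of $\{g=0\}$, where $g$ is the greatest common divisor of $W_3$. If $W_4$ also vanished on $\Xi$, then $h_3\ge10$ and $h_4\ge15$. So at the generic point of $\Xi$ we have $\mathcal J=(y,g)$, which is also the transform of $J_g$. Thus $v(J)=v(J_g)$. Moreover $a_Y(v)\ge v(y)+1\ge v(\mathcal J)+1$, so equality holds in (3.4.1).

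Since $J\subseteq J_g$ and $J$ is cut out by its Rees valuations, $J$ equals $J_g$, $J_g\cap\{v_L\ge5\}$ or $J_g\cap\{v_P\ge6\}$. In the last two cases $h_4+h_5\ge5$, so $\dim W_3\ge5$ and $\deg g\le1$. A linear $g$ must vanish on the line or at the point, since otherwise $\dim W_3\le3$. We may then take $g=x_1$. The remaining assertions follow from the description of the Rees valuations just obtained. ∎

## 4. Deformations of the corresponding $k$-algebras

This section is devoted to the proof of the following result.

**Proposition 4.1.** *Let $J$ be an ideal in the table of Proposition 3.2. Every functional of rank $2\ell(J)$ vanishing on $J^{[2]}$ is cleavable.*

All functionals vanishing on $J^{[2]}$ have rank at most $2\ell(J)$. By Remark 2.2 we may assume that $\lambda$ is general among them. In case (b) the colength of $J_g^2=g^2\mathfrak m^{6-2e}+g\,\mathfrak m^{7-e}+\mathfrak m^8$ depends only on $e=\deg g$. So the pairs $(g,\lambda)$ form a vector bundle over the space of non-zero forms, and we may also assume that $g$ defines a smooth surface when $e>0$.

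Case (d) with $g=1$ is immediate. Let $\mathfrak q_s=(x_1,x_2,x_3,x_4^2-s)$, so that $J=\mathfrak q_0^3$ and $J^{[2]}=\mathfrak q_0^6$. The ideals $\mathfrak q_s^6$ form a flat family, so $\lambda$ extends to linear forms $\lambda_s$ vanishing on them. For general $s$ the rank of $\lambda_s$ is $60$. Each of the two points of the support of $\mathfrak q_s$ contributes at most $30$, so both contribute.

For an irreducible form $g$ set $v_g(f)=\min_j(j+\operatorname{ord}_gf_j)$. Then $v_{x_1}=v_H$, and
$$J_g=\{\operatorname{ord}\ge3\}\cap\{v_g\ge4\},\qquad J_g^2=\{\operatorname{ord}\ge6\}\cap\{v_g\ge8\}.$$
So in every case $J=\bigcap\{v_i\ge\nu_i\}$ and $J^{[2]}=\bigcap\{v_i\ge2\nu_i\}$.

The case $\deg g=3$ is postponed to 4.5. In the other cases we single out one pair $(v,\nu)$, namely $(\operatorname{ord},3)$ for $\mathfrak m^3$, and otherwise $(v_H,4)$, $(v_g,4)$, $(v_L,5)$, $(v_P,6)$ in cases (a), (b), (c), (d). Define $J_-$ and $J_-^{[2]}$ by replacing $\nu$ with $\nu-1$. Put
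$$U=J_-/J,\qquad V_j=\frac{J_-^{[2]}\cap\{v\ge j\}}{J_-^{[2]}\cap\{v\ge j+1\}}\quad(j=2\nu-2,\ 2\nu-1).$$

We regard these as spaces of functions, as follows.

- Outside case (b) with $e=1,2$, the valuation $v$ is monomial, with weights $w_i$, and the spaces consist of weighted homogeneous polynomials. A *point* is $P\in\mathbb A^4\setminus0$. The *arcs at $P$* are $x_i=t^{w_i}(P_i+tq_i)$.
- In case (b) with $e=1,2$, let $R=k[x_1,\dots,x_4]/(g)$. Then $U=R_3$, $V_6=R_6$ and $V_7=R_7\oplus zR_{6-e}$, where $gh+f_7+\cdots$ corresponds to $f_7+zh$. A *point* is $P=(p,\zeta)$, with $p\ne0$, $g(p)=0$ and $\zeta$ a value of $z$. The *arcs at $P$* are $x=t(p+tq)$ with $dg_p(q)=\zeta$.

In both cases $\operatorname{ord}_\gamma\ge v$ for an arc $\gamma$ at $P$. The form $[t^j]\gamma^*$ induces the evaluation at $P$ on $U$ (for $j=\nu-1$) and on $V_j$. For $f\in J_-^{[2]}$, changing $q$ adds to $[t^{2\nu-1}]\gamma^*f$ an arbitrary directional derivative at $P$ of the class of $f$ in $V_{2\nu-2}$.

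**Lemma 4.2.** *Let $\lambda$ have rank $2\ell(J)$ and vanish on $J^{[2]}$. It is cleavable if there are points $P_1,\dots,P_r$ with the following properties.*

1. *On $V_{2\nu-1}$, the form $\lambda$ is a combination of the evaluations at the $P_i$, with non-zero coefficients $c_i$.*
2. *No non-zero element of $V_{2\nu-2}$ is singular at all the $P_i$.*
3. *If $U^\perp\subseteq k^r$ is the annihilator of the values of $U$ at the $P_i$, then the coordinatewise products of pairs of elements of $U^\perp$ do not span $k^r$.*

*Proof.* Choose arcs $\gamma_i$ at $P_i$. By (1), the functional $\lambda-\sum c_i[t^{2\nu-1}]\gamma_i^*$ induces a linear form on $V_{2\nu-2}$. By (2), this form is a combination of values and first derivatives at the $P_i$. After modifying the arcs and subtracting multiples of $[t^{2\nu-2}]\gamma_i^*$, we are left with a functional vanishing on $J_-^{[2]}$.

Taking enough general arcs through the divisors of the valuations, we can write
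$$J_-^{[2]}=\bigcap_{i=r+1}^{r'}\{\operatorname{ord}_{\gamma_i}\ge2n_i\},\qquad \operatorname{ord}_{\gamma_i}J_-\ge n_i\geq1 .$$
Set $n_i=\nu$ for $i\le r$. Then
$$\lambda(f)=\sum_{i=1}^{r'}\operatorname{Res}(\gamma_i^*f\cdot\omega_i),$$
where $\omega_i$ has a pole of order at most $2n_i$. Every functional of this shape vanishes on $J^2$. By Remark 2.2 we may therefore assume that all the pole orders are exactly $2n_i$. We still write $c_i$ for the leading coefficient of $\omega_i$.

The formula extends $\lambda$ to $\prod_i k((t))$, where it defines a non-degenerate pairing. The ideal $\mathfrak c=\prod t^{n_i}k[[t]]$ satisfies $\mathfrak c^\perp=\mathfrak c$. Let $O$ be the sum of $\mathfrak c$ and the image of $S$. It is the local ring of a reduced curve, $O^\perp\subseteq\mathfrak c$ is an ideal of $O$, and
$$\dim O/O^\perp=2\dim O/\mathfrak c\le2\ell(J).$$
The kernel of $S\to O/O^\perp$ is contained in $I_\lambda$, which has colength $2\ell(J)$. Hence $A_\lambda\cong O/O^\perp$.

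For $h\in O^\perp$ and $i\le r$, let $\bar h_i$ be the coefficient of $t^\nu$ on the $i$-th branch. For $f\in J_-$ we have $0=\lambda(hf)=\sum_{i\le r}c_i\bar h_if(P_i)$, so $(c_i\bar h_i)\in U^\perp$. By (3) there is $(e_i)\ne0$ with $\sum e_ic_i^2\bar h_i\bar h_i'=0$ for all $h,h'\in O^\perp$.

Let $w$ be $e_ic_i/t$ on the branches $i\le r$ and zero on the others. Then $\lambda(whh')=0$ for all $h,h'\in O^\perp$, so $wO^\perp\subseteq O^{\perp\perp}=O$. Lemma 2.3 applies. ∎

### 4.3. The cases treated with general points

We take $r$ general points, as follows.

| $J$ | $\mathfrak m^3$ | (a) | (c), $g=1$ | (c), $g=x_1$ | (d), $g=x_1$ |
|---|---|---|---|---|---|
| $\dim U$ | $10$ | $13$ | $11$ | $8$ | $7$ |
| $r$ | $14$ | $18$ | $16$ | $12$ | $11$ |

In each column $\binom{r-\dim U+1}2<r$, so condition (3) of Lemma 4.2 holds. We claim that *no non-zero $f\in V_{2\nu-1}$ is singular at $r$ general points*. This gives (1) for general $\lambda$, by Terracini's lemma. It also gives (2), because $x_4V_{2\nu-2}\subseteq V_{2\nu-1}$.

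By the Alexander–Hirschowitz theorem [A–H], no quintic surface is singular at $14$ general points, and no plane septic is singular at $12$ general points. The first fact is the claim for $\mathfrak m^3$.

For the other cases we use Hirschowitz's Horace method. We specialize some points to a hyperplane, show that $f$ vanishes on it, and divide by its equation. The quotient vanishes at the specialized points and is singular at the others. Recall that general simple points impose independent conditions on a linear system until it is empty.

*Case (a).* Here $f=p_7+x_1p_5+x_1^2p_3+x_1^3p_1$, with ternary forms $p_j$ of degree $j$. Specializing $12$ points to $x_1=0$ gives $p_7=0$. Specializing three more gives $p_5=0$, since $12+9=21$. Now $p_3+x_1p_1$ is singular at three general points, so $p_1=0$ and $p_3$ is a multiple of a fixed triangle. It also vanishes at three further general points, so it is zero.

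*Cases (c) and (d).* Setting $x_4=1$, we write $f=\sum_{i+j\le3}u^iw^jp_{ij}(t)$ as in the next table.

| case | $(u,w,t)$ | conditions | $(s_0,s_1,s)$ |
|---|---|---|---|
| (c), $g=1$ | $(x_2,x_1,x_3)$ | $\deg p_{ij}\le9-2i-2j$ | $(10,3,3)$ |
| (c), $g=x_1$ | $(x_2,x_1,x_3)$ | the same, and $i\le1$ | $(6,3,3)$ |
| (d), $g=x_1$ | $(x_2,x_3,x_1)$ | $\deg p_{ij}\le5-i-j$ | $(7,2,2)$ |

Here $r=s_0+s_1+s$. We first specialize $s_0$ points to $w=0$, and check that $f|_{w=0}=0$.

- In the first row, move successively $5,2,2,1$ of these points to $u=0$. The $p_{i0}$, of degrees at most $9,7,5,3$, acquire in turn $10,9,6,4$ zeros.
- In the third row, move successively $3,1,2,1$ points. The degrees are at most $5,4,3,2$, and the numbers of zeros are $6,5,5,4$.
- In the second row, $p_{00}$ and $p_{10}$ vanish at the six values $t_i$. After division by $\prod(t-t_i)$, the polynomial $p_{00}+up_{10}$ lies in a $6$-dimensional space and vanishes at six general points.

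Divide by $w$, and specialize $s_1$ more points to $w=0$. The restriction of the quotient to $w=0$ lies in a space of dimension $18$, $14$ or $12$ respectively. The new double points impose $3s_1$ conditions on this space, as one sees by placing them on $u=0$. Since $s_0+3s_1=19,15,13$, the restriction vanishes.

Divide by $w$ again. We are left with $p+uq+wq'$, where $p,q,q'\in k[t]$ have degrees at most $2s-1,s,s$. This polynomial is singular at $s$ general points, so it is divisible by $\prod_{i=1}^s(t-t_i)$. The quotient lies in a space of dimension $s+2$. It vanishes at $s_1\ge2$ general points of $w=0$ and at $s$ general points, so it is zero. The claim is proved.

### 4.4. The case of a plane or a quadric

Let $J=J_g$ with $e=1,2$, and let $\Xi=\{g=0\}\subset\mathbb P^3$. On $V_7$ the functional $\lambda$ is a general pair $(F,G)\in R_7^*\oplus R_{6-e}^*$. Consider
$$\varphi\colon R_3\oplus R_{2-e}\to R_4^*,\qquad(b,b')\mapsto F(b\,\cdot)+G(b'\,\cdot).$$
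Source and target have dimensions $13$ and $15$ if $e=1$, and $17$ and $25$ if $e=2$.

Since $R$ is a domain, for fixed $(b,b')\ne0$ the value of $\varphi$ is a surjective linear function of $(F,G)$. By generic smoothness, $\varphi$ is injective and its image is transverse to $\Xi\subset\mathbb P(R_4^*)$. So the quartics annihilating the image form a pencil with finite reduced base scheme if $e=1$, and a system without base points if $e=2$.

In both cases two of these quartics, $q$ and $q'$, meet on $\Xi$ in $r=16e$ distinct points $p_i$. The forms $F$ and $G$ vanish on the ideal $(q,q')$ of these points. Hence $F=\sum c_i\operatorname{ev}_{p_i}$ and $G=\sum c_i'\operatorname{ev}_{p_i}$. The pairs $(F,G)$ having such an expression with all $c_i\ne0$ form a dense constructible set, so we may assume that ours does.

The points $P_i=(p_i,c_i'/c_i)$ then satisfy condition (1) of Lemma 4.2. A sextic on $\Xi$ singular at all the $p_i$ lies in the unmixed ideal $(q,q')^2$, so it is zero. This is condition (2).

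By the Cayley–Bacharach theorem there is $\kappa\in(k^*)^r$ annihilating the values of $R_{e+4}$. Comparing dimensions gives $U^\perp=\kappa R_{e+1}$. The products of its elements lie in $\kappa^2R_{2e+2}$, which is a proper subspace of $k^r$ because $2e+2\le e+4$. This is condition (3).

### 4.5. The case of a cubic

Let $J=(g)+\mathfrak m^4$, where $\Xi=\{g=0\}$ is a smooth cubic surface with homogeneous coordinate ring $R$. The spaces $R_4,R_5,R_7$ have dimensions $31,46,85$. The functional $\lambda$ vanishes on $\mathfrak m^8$ and induces a general $F\in R_7^*$. We shall construct a reduced Gorenstein curve $S/\mathfrak p$, with $\lambda(\mathfrak p)=0$, whose conductor contains the image of $\mathfrak m^7$. Since $F\ne0$, Lemma 2.4 will show that $\lambda$ is cleavable.

For $i\le3$ we have $\dim R_i<\dim R_{7-i}$, so a count of parameters gives
$$F(bR_{7-i})\ne0\quad\text{for all }0\ne b\in R_i,\ i\le3.\tag{4.5.1}$$
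Consequently $a\mapsto\lambda(a\,\cdot)$ maps $\mathfrak m^4$ onto $(S/J)^*$. As $\lambda(gJ)=0$, there is $f\in I_\lambda$ with initial form $g$.

*A family of vector bundles.* Let $p\in\Xi$ be defined by the linear forms $\mathbf l=(l_1,l_2,l_3)$, and write $g=\mathbf l\cdot\mathbf q$. Set
$$M_i=\{\mathbf c\in R_{i+1}^3:\mathbf l\cdot\mathbf c=0\}=\{\mathbf l\times\mathbf a+b\mathbf q:\ \mathbf a\in R_i^3,\ b\in R_{i-1}\}.$$
Then $M_i=H^0(\mathcal E(i))$, where $\mathcal E=\ker(\mathbf l\colon\mathcal O_\Xi(1)^3\to\mathcal O_\Xi(2))$. This is a vector bundle of rank $2$ with determinant $\mathcal O_\Xi(1)$, and $\mathcal E(1)$ is globally generated. The wedge product $M_i\times M_j\to R_{i+j+1}$ is given by $\mathbf c\times\mathbf c'=(\mathbf c\wedge\mathbf c')\mathbf l$. For $\mathbf c=\mathbf l\times\mathbf a+b\mathbf q$ we have
$$\mathbf c\wedge(\mathbf l\times\mathbf a')=\mathbf c\cdot\mathbf a',\qquad\mathbf c\wedge\mathbf q=-\mathbf a\cdot\mathbf q.\tag{4.5.2}$$

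Let $\mathcal K=\Omega_{\mathbb P^3}(1)|_\Xi$. As $p$ varies, the spaces $M_3$ form a bundle $\mathcal M$ of rank $48$, with an exact sequence
$$0\to\mathcal M\to\mathcal K\otimes R_4\to\mathcal O_\Xi\otimes R_5\to\mathcal O_\Xi(5)\to0 .$$
Thus $\det\mathcal M=\mathcal O_\Xi(-26)$. The skew form $F(s\wedge s')$ on $\mathcal M$ takes values in $\det\mathcal K=\mathcal O_\Xi(-1)$. Its pfaffian is a section of $\mathcal O_\Xi(26-24)$, so it has a zero. Hence
$$F(s\wedge M_3)=0\quad\text{for some }p\in\Xi\text{ and some }0\ne s\in M_3.\tag{4.5.3}$$

*The zero scheme of $s$.* Let $D$ be its divisorial part, of degree $\delta$. Put $m=h^0(\mathcal O_\Xi(D))$ and $h=h^0(\mathcal E(3)(-D))$. The kernel of $s\wedge$ on $M_3$ has dimension $m$. So, for given $(p,s)$, the forms $F$ satisfying (4.5.3) make up a space of dimension $37+m$.

Let $H$ be a smooth plane section missing $p$. The bundle $\mathcal E|_H\cong\Omega_{\mathbb P^2}(2)|_H$ has degree $3$, is globally generated and has no trivial quotient. It is therefore stable on the elliptic curve $H$. Restricting repeatedly to $H$ gives
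$$h\le\sum_{j\ge0}\max(0,21-2\delta-6j),\qquad m\le\sum_{j\ge0}h^0(\mathcal O_H(D-jH)).$$
So $\delta\le10$, and we have the following bounds.

| $\delta$ | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|---|---|---|---|---|
| $m\le$ | 1 | 2 | 4 | 5 | 7 | 10 | 12 | 15 | 19 | 22 |
| $h\le$ | 40 | 33 | 27 | 21 | 16 | 12 | 8 | 5 | 3 | 1 |

Only finitely many classes of divisors occur. The forms $F$ arising from a given non-zero class depend on at most
$$2+(m-1)+(h-1)+(37+m)\le82<85$$
parameters. Hence $D=0$ for general $F$.

The triples $(p,[s],F)$ with $D=0$ form a vector bundle over an open subset of $\mathbb P(\mathcal M)$. This irreducible variety dominates $R_7^*$. We may therefore take $(p,s)$ general, and then the zero scheme $\Gamma$ of $s$ is finite and reduced by Bertini's theorem.

*The curve.* Since $\Xi$ is smooth, the hypersurface $f=0$ contains a smooth formal curve with tangent direction $p$. So $f=\tilde{\mathbf l}\cdot\tilde{\mathbf q}$, where $\tilde{\mathbf l}$ has linear part $\mathbf l$ and the entries of $\tilde{\mathbf q}$ lie in $\mathfrak m^2$. We take for $\mathbf q$ the quadratic part of $\tilde{\mathbf q}$.

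Let $\widetilde M\subset(S/f)^3$ be the module of the vectors $\tilde{\mathbf l}\times\mathbf a+b\tilde{\mathbf q}$. It has a wedge product, given by the formulas (4.5.2). Let $\widetilde M^i$ consist of its vectors with entries of order at least $i+1$. Then $\widetilde M^i/\widetilde M^{i+1}=M_i$.

Any lift $\tilde s\in\widetilde M^3$ of $s$ satisfies $\lambda(\tilde s\wedge\widetilde M^3)=0$. By (4.5.1) and (4.5.2), the form $F$ induces surjections $M_{6-i}\to M_i^*$ for $i=2,1,0$. Correcting $\tilde s$ successively by elements of $\widetilde M^4$, $\widetilde M^5$ and $\widetilde M^6$, we obtain $\lambda(\tilde s\wedge\widetilde M)=0$.

Write $\tilde s=\tilde{\mathbf l}\times\mathbf a+b\tilde{\mathbf q}$, with $\mathbf a$ of order at least $3$ and $b$ of order at least $2$. By (4.5.2), $\lambda$ vanishes on the ideal
$$\mathfrak p=(\tilde{\mathbf l}\cdot\tilde{\mathbf q},\ \ \tilde{\mathbf l}\times\mathbf a+b\tilde{\mathbf q},\ \ \mathbf a\cdot\tilde{\mathbf q}).$$
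Up to sign, its five generators are the $4\times4$ pfaffians of a skew $5\times5$ matrix whose entries are $b$ and the components of $\tilde{\mathbf l},\mathbf a,\tilde{\mathbf q}$.

Replace these entries by their parts of degrees $2,1,3,2$. We get pfaffians of degrees $3,4,4,4,5$ which define $\Gamma$. By [B–E] they generate the homogeneous ideal of $\Gamma$. Moreover this ideal is Gorenstein with last shift $10$, and its syzygies are generated by the rows of the matrix. These syzygies lift, so the tangent cone of $O=S/\mathfrak p$ is the reduced cone over $\Gamma$.

Thus $O$ is a reduced Gorenstein curve with $\deg\Gamma$ smooth branches. The Hilbert function of $\Gamma$ equals $\deg\Gamma$ in all degrees greater than $10-4=6$. Therefore $\mathfrak m^7O=t^7\widetilde O$, and this ideal lies in the conductor. This completes the proof of Proposition 4.1. ∎

## 5. The locus $\mathcal Hilb^G_d(\mathbb P^4)$ for $d\le71$

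**Proposition 5.1.** *If $\lambda$ is an uncleavable functional in four variables, of rank $d$ with $2\le d\le71$, then $d=70$ and $\lambda(\mathfrak m^8)=0$.*

*Proof.* Let $J=\overline{I_\lambda}$. By Theorem C we have $\ell(J)\le35$, and $a(v)\le v(J)+1$ for each Rees valuation.

Suppose that $J\ne\mathfrak m^4$. Then $J$ is in the table of Proposition 3.2, and $\lambda(J^{[2]})=0$ by Theorem C(3). So $d=2\ell(J)$ by (2.1). This contradicts Proposition 4.1.

Thus $J=\mathfrak m^4$ and $d=70+\operatorname{rk}(\lambda|\mathfrak m^4)$. Suppose that the last rank is $1$. Then $J^\perp$ has codimension $1$ in $\mathfrak m^4$, so it contains $\mathfrak m^5$. The restriction of $\lambda$ to octics has middle catalecticant of rank $1$, so it is the evaluation at a point $p$. The quartic parts of the elements of $I_\lambda\subseteq J^\perp$ then all vanish at $p$, contradicting $\overline{I_\lambda}=\mathfrak m^4$. Hence $\lambda|\mathfrak m^4=0$. ∎

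*Proof of Theorems A and B.* Let $X$ be a general point of a component of $\mathcal Hilb_d^G(\mathbb P^4)$. The connected components of $X$ deform independently, so each of them is a reduced point or is uncleavable. For $d\le69$, Proposition 5.1 shows that $X$ is reduced. This proves Theorem A.

For $d=70,71$, either $X$ is reduced, or it is the union of $d-70$ reduced points and of $\operatorname{Spec}A_\lambda$, where $\operatorname{rk}\lambda=70$ and $\lambda(\mathfrak m^8)=0$. These algebras are the compressed ones with Hilbert function $(1,4,10,20,20,10,4,1)$ (see [Ia]). The functionals in question form an open subset of a vector space, so such schemes $X$ form a single irreducible family. This proves Theorem B. ∎

*Remark 5.2.* By Theorem A, a finite Gorenstein subscheme of any $\mathbb P^N$ is smoothable if its local rings have embedding dimension at most $4$ and degree at most $69$. By Theorem C(1), an uncleavable Gorenstein algebra of embedding dimension $n$ has degree at least $2n+2$. Together these facts recover, in characteristic zero and for every $N$, the irreducibility theorem of [C–N].

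*Remark 5.3.* We have not determined the least $d$ for which $\mathcal Hilb^G_d(\mathbb P^4)$ is reducible. Theorem A raises the lower bound for it from $15$ to $70$.
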